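\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\E{{\mathcal E}}
\def\LL{{\mathcal L}}
\def\OO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\q{{\mathfrak q}}
\def\dd{{\mathrm d}}
\def\del{\partial}
\def\var{\operatorname{Var}}
\def\ord{\operatorname{ord}}
\def\re{\operatorname{Re}}
\def\res{\operatorname{Res}}
\def\tr{\operatorname{tr}}
\def\im{\operatorname{im}}
\def\diag{\operatorname{diag}}

\begin{document}

\title[De Rham Cohomology of Connections]
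{De Rham Cohomology of Connections on Complements of Complex Affine
Varieties in Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a Zariski-open subset of $\C^n$ and $\E$ an integrable
algebraic connection on $U$, of any rank and with arbitrary, possibly
irregular, singularities. We give an explicit truncation of the
Mayer-Vietoris de Rham complex of $\E$ from which $H^i_{dR}(U,\E)$ and
the groups with support are obtained by linear algebra. For input with
rational coefficients this computes their dimensions in polynomial
space, and bases in single exponential time.

The main tool is a maximum principle, with optimal constant, for the
exponents of a connection along the exceptional divisors of a
resolution.

For holonomic modules given by generators and relations no such
algorithm exists: that problem is hard for exponential space.
\end{abstract}

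\maketitle
\tableofcontents

\section{Introduction}
The algebraic de Rham cohomology of an integrable connection $\E$ on a
smooth complex variety is finite dimensional, although the complex that
defines it is not. By P.~Deligne \cite{De} it is the cohomology of the
local system of horizontal sections if $\E$ has regular singularities.
In the irregular case it is not determined by that local system. In
either case, to compute it one has to know where the complex may be cut
off.

T.~Oaku and N.~Takayama \cite{OT} found a way to do so for the
complement of a hypersurface in $\C^n$. U.~Walther \cite{W} then proved
that the de Rham cohomology of the complement $U$ of an arbitrary affine
variety is computable, also with supports. His method applies to any
complex of modules over the Weyl algebra with holonomic cohomology. It
rests on Gr\"obner bases, and it is not expected to run in less than
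doubly exponential time (see \cite{Ba2}).

The single exponential results in the literature concern constant
coefficients. They give the first $\ell$ Betti numbers for fixed $\ell$
(S.~Basu \cite{Ba1}, see also \cite{BK}), and all Betti numbers of a
smooth projective variety (P.~Scheiblechner \cite{S2}). There are also
bounds for forms that generate the cohomology, due to Deligne and
A.~Dimca \cite{DD} for complements of hypersurfaces and to Scheiblechner
\cite{S3} for smooth affine varieties. Bounds for generators do not tell
which forms are exact. For irregular connections, boundedness in terms
of rank and irregularity is studied in \cite{HT} and \cite{Mo2}.

Our result covers all degrees, all $U$ and all connections.

\begin{mainthm}
Let $\E$ be an integrable connection of rank $m$ on
$U=\C^n\setminus\var(f_1,\ldots,f_r)$, and let
$Z=\var(g_1,\ldots,g_s)$. Assume that these data are given by
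polynomials of degree at most $d$ with integer coefficients of at most
$\tau$ bits.
\begin{enumerate}
\item The dimensions of all $H^i_{dR}(U,\E)$ and $H^i_{dR,Z}(U,\E)$ can
be computed in space polynomial in $n,m,d,\tau,\log(r+s)$. Bases can be
computed in time exponential in such a polynomial.
\item If an exponent bound $\kappa\ge1$ is supplied, bases can be
computed with $(nmd\kappa(r+s))^{O(n)}\tau^{O(1)}$ bit operations.
\end{enumerate}
\end{mainthm}

An exponent bound is a bound for the local exponents of the ordinary
differential system that $\E$ induces on a general line. For the trivial
connection, which is the case of Walther's main theorem, one can take
$\kappa=1$. The problem is already PSPACE-hard in that case
(Remark \ref{optimal}).

Behind the theorem is a bound for generators \emph{and primitives}. On
the complement of a hypersurface $f=0$ put
$\lambda=\lceil\kappa+(m-1)/2\rceil$. Then every class of degree $q$ is
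represented with denominator $f^{q+\lambda+1}$, and to pass from an
exact form to a primitive one raises the level of the pole order
filtration by at most $n+2\lambda+2$ (Corollary \ref{affine}). These
numbers depend neither on the singularities of $f$ nor on the
irregularity of $\E$.

The paper is arranged as follows. Section \ref{sec-setup} describes the
input and recalls two results on which we build: the resolution of
turning points by K.~Kedlaya and T.~Mochizuki, and the logarithmic
complex of H.~Esnault and C.~Sabbah. A resolution occurs only in the
proofs, and is never computed.

In section \ref{sec-lattice} we show that the exponents along all
exceptional divisors are controlled by those on a general line, with a
loss of $(m-1)/2$. This is the central step. Section \ref{sec-truncate}
turns it into the bounds for generators and primitives. Section
\ref{sec-exponents} provides an a priori exponent bound, and section
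\ref{sec-algorithm} contains the algorithm.

One would like to have the theorem for all holonomic modules, since that
is the scope of the Gr\"obner basis method. In section \ref{sec-hard} we
prove that this is impossible.

\section{De Rham Cohomology of a Connection}
\label{sec-setup}

\subsection{Notation}\label{notation}
Let $f_1,\ldots,f_r$ and $g_1,\ldots,g_s$ be nonzero polynomials in
$x_1,\ldots,x_n$. Put $U_i=\C^n\setminus\var(f_i)$, $U=\bigcup U_i$ and
$Z=\var(g_1,\ldots,g_s)$. The case $s=0$ gives cohomology without
supports.

The connection $(\E,\nabla)$ is given by a frame on each $U_i$. In that
frame
\[
\nabla=\dd+f_i^{-1}\sum_\mu A_{i,\mu}\,\dd x_\mu ,
\]
and the frames are related by transition matrices $T_{ij}/(f_if_j)$.
Here $A_{i,\mu}$ and $T_{ij}$ are polynomial $m\times m$ matrices. Every
integrable algebraic connection on a nonempty Zariski-open set can be
written in this way, for suitable $f_i$. We let $d\ge2$ bound the
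degrees of all these polynomials. In statements about complexity their
coefficients are integers of at most $\tau\ge1$ bits. Elsewhere they may
be complex.

\subsection{The Mayer-Vietoris complex}
For $\emptyset\ne I\subseteq\{1,\ldots,r\}$ and
$J\subseteq\{1,\ldots,s\}$ set
$f_{I,J}=\prod_{i\in I}f_i\prod_{j\in J}g_j$ and
$U_{I,J}=\C^n\setminus\var(f_{I,J})$. We call $|I|+|J|-1$ the \v Cech
degree of $(I,J)$. As in \cite{W}, the hypercohomology
$H^i_{dR,Z}(U,\E)$ of $\Omega_U^\bullet\otimes\E$ with supports in $Z$
is the cohomology of the total complex
\begin{equation}\label{MV}
MV^i=\bigoplus_{|I|+|J|-1+q=i}\Gamma(U_{I,J},\Omega^q\otimes\E).
\end{equation}
Indeed, for fixed $q$ the \v Cech differential computes
$H^\bullet_Z(U,\Omega^q\otimes\E)$. These groups vanish above degree
$n$, so $H^i_{dR,Z}(U,\E)=0$ for $i>2n$.

\subsection{Exponents}
Restrict one of the connection matrices to a line, and let $t$ be a
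local coordinate at a point of the line or at infinity. By the
Levelt--Turrittin theorem there is a formal fundamental matrix $\Psi$ of
horizontal sections. The entries of $\Psi$ and $\Psi^{-1}$ are formal
linear combinations of terms $e^{\phi}t^c(\log t)^j$, where $c\in\C$ and
$\phi$ is a polynomial without constant term in a root of $1/t$.

\begin{df}
A number $\kappa\ge0$ is an \emph{exponent bound} if, for each of the
$r$ frames and at each point of a general line (infinity included), all
terms that occur in $\Psi$ and $\Psi^{-1}$ have $\re c\ge-\kappa$.
\end{df}

\subsection{Resolution of turning points}\label{resolution}
Let $X$ be a smooth irreducible quasi-projective variety of dimension
$n$, $H$ an effective divisor, $L$ a vector bundle of rank $m$, and
\[
\nabla:L\to\Omega^1_X(H)\otimes L
\]
an integrable connection. Consider a projective, generically finite
surjection $\pi:\tilde X\to X$, with $\tilde X$ smooth and irreducible,
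such that the support $E$ of $\tilde H=\pi^*H$ has simple normal
crossings. Put $\tilde L=\pi^*L$ and $M=\tilde L(*E)$. At a point
$p\in\tilde X$ we use coordinates $z_1,\ldots,z_n$ with
$E=\{z_1\cdots z_l=0\}$.

\begin{df}
A basis $e_1,\ldots,e_m$ of $\hat\OO_p\otimes M$ over $\hat\OO_p(*E)$ is
\emph{normal} if its connection matrix is
\[
\diag(\dd\phi_1,\ldots,\dd\phi_m)+\sum_{k\le l}C_k\frac{\dd z_k}{z_k},
\qquad \phi_i\in\hat\OO_p(*E).
\]
Here the $C_k$ are commuting, constant, upper triangular matrices with
diagonal entries $c_{k,i}$, and their $(i,j)$ entries vanish unless
$(\phi_i,c_{1,i},\ldots,c_{l,i})=(\phi_j,c_{1,j},\ldots,c_{l,j})$.
\end{df}

A normal basis induces normal bases of the dual, of the exterior powers,
and of the restriction to a smooth subvariety transversal to all strata
of $E$.

\begin{thm}[Kedlaya, Mochizuki]\label{KM}
One can choose $\pi$ so that $M$ has an unramified good formal structure
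at every point. In particular $M$ has a normal basis at every point.
\end{thm}

A good formal structure exists after blowing up, by \cite[Theorem
8.1.3]{Ke} or \cite[Theorem 16.2.1]{Mo1}; see also \cite[Theorem
2.4]{ES}. Its ramification indices are bounded \cite[\S4.3]{ES}, so a
Kawamata covering \cite[Theorem 17]{Ka} removes the ramification. A
normal basis is obtained by writing the regular factors with constant
matrices. We fix such a $\pi$.

The \emph{Deligne--Malgrange lattice} $\LL_0\subseteq M$ is the locally
free subsheaf whose completions are spanned by the normal bases with
$0\le\re c_{k,i}<1$. Let $\LL_{q+1}$ be generated by $\LL_q$ and its
derivatives along vector fields tangent to $E$. The following result
extends Deligne's theory of good lattices on curves.

\begin{thm}[{\cite[Theorem 1.3]{ES}}]\label{ES}
Let $X$ be projective. For each effective divisor $\Delta$ supported on
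$E$, the inclusion of
$\Omega^\bullet_{\tilde X}(\log E)\otimes\LL_\bullet(\Delta)$ into
$\Omega^\bullet_{\tilde X}\otimes M$ is a quasi-isomorphism.
\end{thm}

To use this theorem we must know how far $\LL_0$ is from $\tilde L$,
without any information about $\pi$. That is our next task.

\section{Locating the Deligne--Malgrange lattice}
\label{sec-lattice}
We keep the setting of subsection \ref{resolution}. Let $V$ be the space
of rational sections of $\tilde L$, and $F$ a component of $E$. We write
$\ord_F$ for the order along $F$ with respect to $\tilde L$, and
$h_F\ge1$ for the multiplicity of $F$ in $\tilde H$. Pick $p\in F$,
coordinates with $F=\{z_1=0\}$, and a normal basis. Define
\begin{equation}\label{nu}
\nu_F\Big(\sum a_ie_i\Big)=\min_i\,(\ord_{z_1}a_i+\re c_{1,i}).
\end{equation}
This is the valuation of the Deligne--Malgrange filtration (cf.\
\cite[\S2.7]{Mo1}). The next two lemmas record what we need about it.
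They use only the existence of normal bases, so they also apply to
duals, exterior powers and transversal restrictions. Let $K_p$ be the
fraction field of $\C[[z_2,\ldots,z_n]]$.

\begin{lem}\label{intrinsic}
The function $\nu_F$ on $V$ and the set of classes of the $c_{1,i}$
modulo $\Z$ do not depend on $p$, on the coordinates or on the normal
basis. For real $a$, the lattice $\{\nu_F\ge a\}$ in
$V\otimes K_p((z_1))$ is spanned by elements of $V$.
\end{lem}

\begin{proof}
If the $z_k$ are replaced by $u_kz_k$ with units $u_k$, the matrix
$\exp(\sum C_k\log u_k)$ transforms a normal basis into one for the new
coordinates. It does not change (\ref{nu}). Since $F$ is irreducible, it
therefore suffices to compare two normal bases at points $p,p'\in F$,
possibly equal, that lie in the domain of one algebraic coordinate
system.

The completion of the function field along $F$ is $K((z_1))$, where $K$
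is the kernel of $\del/\del z_1$. The field $K$ embeds in $K_p$ and in
$K_{p'}$. Let $K'$ be an algebraically closed field containing both over
$K$. Put $V'=V\otimes K'((z_1))$ and
$\theta=\nabla_{z_1\del/\del z_1}$. After multiplication of the $e_i$ by
units of $K'[[z_1]]$, the matrix of $\theta$ in either basis has the
form $\diag(\q_i)+C_1$ with $\q_i\in z_1^{-1}K'[z_1^{-1}]$.

For $\q\in z_1^{-1}K'[z_1^{-1}]$ and $c\in\C$, let $V'_{\q,c}$ be the
space of vectors killed by a power of $\theta-\q-c$. This operator is
injective on the blocks with $\q_i\ne\q$, as one sees from lowest terms.
Hence $V'_{\q,c}$ is the $K'$-span of the $z_1^je_i$ with $\q_i=\q$ and
$c_{1,i}+j=c$. So $\{\nu_F\ge a\}$ is the $K'[[z_1]]$-span of the
$V'_{\q,c}$ with $\re c\ge a$. This description involves no basis, and
the first assertion follows.

It also shows that the lattice is stable under
$\operatorname{Aut}(K'/K)$. For large $N$ the lattice corresponds to a
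subspace of $(z_1^{-N}\tilde L/z_1^N\tilde L)_F\otimes_KK'$, which is
therefore defined over $K$. This gives the second assertion.
\end{proof}

A basis $b_i$ of $V$ is \emph{orthogonal} for $\nu_F$ if
$\nu_F(\sum a_ib_i)=\min(\ord_Fa_i+\nu_F(b_i))$. By the lemma it then
remains orthogonal over $K_p((z_1))$. Consequently its dual basis and
its wedge products $b_I$ are orthogonal too, with values $-\nu_F(b_i)$
and $\sum_{i\in I}\nu_F(b_i)$.

Two valuations defined by chains of lattices always have a common
orthogonal basis (two points of the building of $GL_m$ lie in one
apartment). So we can choose a basis $b_1,\ldots,b_m$ of the stalk
$\tilde L_F$ at the generic point of $F$ that is orthogonal for $\nu_F$.
We put
\[
\mu_i(F)=-\nu_F(b_i),\qquad \mu_1(F)\ge\cdots\ge\mu_m(F).
\]
The maximum of $|\nu_F-\ord_F|$ on $V\setminus\{0\}$ is
$\max_i|\mu_i(F)|$.

\begin{lem}\label{restrict}
\hfill
\begin{enumerate}
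\item $\LL_0$ is the sheaf of sections of $M$ with $\nu_F\ge0$ for all
$F$.
\item There is a dense open set $F^\circ\subseteq F$ with the following
property. If a smooth subvariety $S$ is transversal to $F$ at
$p\in F^\circ$, and $C$ is the component of $S\cap F$ through $p$, then
the $b_i|_S$ are a frame of $\tilde L|_S$ at $p$, are orthogonal for
$\nu_C$, and satisfy $\nu_C(b_i|_S)=\nu_F(b_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
For real $a$ let $\LL^a$ be the sheaf of sections of $M$ with
$\nu_F\ge a$ for all $F$. It is coherent and reflexive. Its completion
at $p$ is the free module on the vectors
$e_i\prod_kz_k^{\lceil a-\re c_{k,i}\rceil}$, because both modules are
reflexive and they agree in codimension one by Lemma \ref{intrinsic}.
For $a=0$ this is (1).

Let $z$ be an equation of $F$ at its generic point. Up to powers of $z$
there are only finitely many families
$z^{\lceil a-\nu_F(b_i)\rceil}b_i$. Choose $F^\circ$ disjoint from the
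other components, and so that near $F^\circ$ each family is a frame of
its $\LL^a$ and the $b_i$ are a frame of $\tilde L$. At $p\in F^\circ$
we now have two bases of each completed $\LL^a$. Their restrictions to
$S$ span the same module, and this is (2).
\end{proof}

We also need the residue theorem along a curve on a surface \cite{Pa}.
Let $C$ be a smooth projective curve on a smooth surface and $\Theta$ a
rational $2$-form. At $p\in C$ take coordinates with $C=\{z_1=0\}$, and
expand $\Theta$ over $\C((z_2))((z_1))$. Let $\res_p\Theta$ be the
coefficient of $\dd z_1\wedge\dd z_2/(z_1z_2)$. Then
\begin{equation}\label{residue}
\sum_{p\in C}\res_p\Theta=0.
\end{equation}
Indeed, up to a constant factor these residues are integrals over small
tori. Together the tori bound a circle bundle over the complement of
some discs in $C$, and $\Theta$ is holomorphic near that bundle.

Call $F$ \emph{exceptional} if $\dim\pi(F)<n-1$. The following is our
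maximum principle. The use of a gap between consecutive $\mu_i$ in its
proof is in the spirit of the Grauert--M\"ulich theorem.

\begin{thm}\label{maximum}
If $|\nu_F-\ord_F|\le\kappa h_F$ for all components $F$ of $E$ that are
not exceptional, then for all components
\[
|\nu_F-\ord_F|\le\Big(\kappa+\frac{m-1}2\Big)h_F .
\]
\end{thm}

\begin{proof}
Put $\delta_j(F)=\mu_1(F)+\cdots+\mu_j(F)$. Then $-\delta_j(F)$ is the
minimum of $\nu_F$ on $\bigwedge^j\tilde L_F$. Fix $\gamma>1$ and set
$\beta_j=j\kappa+\gamma j(m-j)/2$. We shall show that
\begin{equation}\label{barrier}
\delta_j(F)\le\beta_jh_F\qquad\text{for all $F$ and }1\le j\le m.
\end{equation}
For $j=1$ and $\gamma\to1$ this is the required upper bound for $\mu_1$.
The lower bound for $\mu_m$ follows by passing to the dual.

\smallskip\emph{Step 1: a gap.} Suppose that (\ref{barrier}) fails. Let
$\varepsilon>0$ be the maximum of $\delta_j(F)/h_F-\beta_j$ over all $j$
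and $F$. Fix a $j$ for which it is attained, and let $\cS$ be the set of
components that attain it for this $j$. By hypothesis all members of
$\cS$ are exceptional. For $F\in\cS$ we have
$\delta_{j\pm1}(F)\le(\beta_{j\pm1}+\varepsilon)h_F$, with
$\delta_0=\beta_0=0$. So if $j<m$,
\begin{equation}\label{gap}
\mu_j-\mu_{j+1}=2\delta_j-\delta_{j-1}-\delta_{j+1}
\ge(2\beta_j-\beta_{j-1}-\beta_{j+1})h_F=\gamma h_F .
\end{equation}

\smallskip\emph{Step 2: an almost invariant line.} For each $F\in\cS$
choose a frame of $L$ near the generic point of $\pi(F)$. Some wedge
product $v$ of $j$ of its members has $\nu_F(v)=-\delta_j(F)$. Let
$I_0=\{1,\ldots,j\}$. By (\ref{gap}),
\[
\nu_F(b_I)\ge-\delta_j(F)+\gamma h_F\qquad(I\ne I_0).
\]
Hence the coefficient of $b_{I_0}$ in $v$ is a unit along $F$, and $v$
together with the other $b_I$ is a basis of $\bigwedge^j\tilde L_F$.
Write
\[
\nabla v=\omega\otimes v+\sum_{I\ne I_0}\omega_I\otimes b_I .
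\]
The rational $1$-forms $\omega,\omega_I$ have poles of order at most
$h_F$ along $F$. (The sum is empty if $j=m$.) Shrink $F^\circ$ so that
near it these forms are sections of $\Omega^1(\tilde H)$, the
coefficients of $v$ are regular, and the coefficient of $b_{I_0}$ is
invertible. Since $\gamma>1$, on each $S$ as in Lemma \ref{restrict} we
get
\begin{equation}\label{almost}
\nu_C(v)=-\delta_j(F),\qquad
\nu_C(\nabla_\xi v-\omega(\xi)v)>-\delta_j(F)
\end{equation}
for every vector field $\xi$ on $S$ that has no pole along $C$.

\smallskip\emph{Step 3: a contracted curve.} Among the images $\pi(F)$
with $F\in\cS$ choose one of maximal dimension, and call it $W$. Let $x$
be a general point of $W$. Then every $F\in\cS$ that meets $\pi^{-1}(x)$
has image $W$. Moreover, for these $F$ the fiber $F_x$ is smooth and
projective of positive dimension, the other components of $E$ cut a
normal crossing divisor on it, $F^\circ\cap F_x$ is dense in it, and the
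frame from Step 2 is defined at $x$.

Take a connected component of $\pi^{-1}(x)$ that meets a member of
$\cS$. It lies in $E$, and it is the fiber over a point $x'$ of the
Stein factorization $X'$ of $\pi$. Some component of the pullback of $H$
to $X'$ passes through $x'$. Its strict transform meets our fiber and is
not exceptional, so it is not in $\cS$. By connectedness the fiber
contains a point of $F\cap F_0$ for some $F\in\cS$ and some
$F_0\notin\cS$.

Cut $F_x$ down to a curve by general hyperplanes, and let $C$ be a
component of this curve that meets $F_0$. Then $C$ is smooth and
projective and meets $F^\circ$. It meets the other components of $E$
transversally and one at a time. Take $\dim W$ functions on $X$ that
restrict to local coordinates of $W$ centered at $x$. Together with the
hyperplanes they define, near $C$, a smooth surface $S\subseteq\tilde X$
that is transversal to the strata of $E$ and has $S\cap F=C$.

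\smallskip\emph{Step 4: residues.} Let $t$ be the pullback of an
equation of $H$ at $x$, and consider on $S$ the form
$\Theta=(\dd t/t)\wedge\omega$. Fix $p\in C$. Choose coordinates with
$F=\{z_1=0\}$ and $S=\{z_3=\cdots=z_n=0\}$. If a second component $F'$
passes through $p$, let it be $\{z_2=0\}$ and put $h'=h_{F'}$,
$\delta'=\delta_j(F')$. Otherwise put $h'=\delta'=0$ and $c_{2,i}=0$. In
both cases $t$ is a unit times $z_1^{h_F}z_2^{h'}$.

Write $v|_S=\sum a_ie_i$ in the restriction of a normal basis of
$\bigwedge^jM$ at $p$. By Lemma \ref{intrinsic} this basis computes
$\nu_C$. Let $i$ be the largest index with
$\ord_{z_1}a_i+\re c_{1,i}=-\delta_j(F)$, and compare the coefficients
of $e_i$ in (\ref{almost}). The off-diagonal entries of $C_1,C_2$
contribute only coefficients $a_{i'}$ with $i'>i$ and
$c_{1,i'}=c_{1,i}$. These have higher order in $z_1$ than $a_i$.
Dividing by $a_i$ we find
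\[
\omega\equiv\frac{\dd a_i}{a_i}+\dd\phi_i
+c_{1,i}\frac{\dd z_1}{z_1}+c_{2,i}\frac{\dd z_2}{z_2},
\]
modulo forms whose coefficients with respect to $\dd z_1/z_1$ and
$\dd z_2/z_2$ have positive order in $z_1$. Such forms contribute
nothing to $\res_p\Theta$.

In $\C((z_2))((z_1))$ the element $a_i$ is its leading monomial
$z_1^{\alpha_1}z_2^{\alpha_2}$ times an element that has a logarithm.
Exact $2$-forms have residue zero, so
\[
\res_p\Theta=h_F(\alpha_2+c_{2,i})-h'(\alpha_1+c_{1,i}).
\]
We have $\alpha_1+\re c_{1,i}=-\delta_j(F)$ by the choice of $i$. We
have $\alpha_2+\re c_{2,i}\ge-\delta'$ because $v$ is a regular section
of $\bigwedge^j\tilde L$ at $p$. Therefore
\[
\re\res_p\Theta\ge h'\delta_j(F)-h_F\delta' .
\]
The right side is nonnegative, since $F$ maximizes $\delta_j(F)/h_F$. It
is positive for $p\in F_0$. This contradicts (\ref{residue}).
\end{proof}

\begin{rem}
The constant $(m-1)/2$ is optimal for every $m$. Let $f$ be a squarefree
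form of degree $k\ge3$ on $X=\C^2$ and $H$ its divisor. Put
$\sigma=x_1\dd x_2-x_2\dd x_1$ and $a=(2-k)/(2k)$. For any form $g$ of
degree $2k-4$ the connection
\[
\dd+\frac1f\begin{pmatrix}a\,\dd f&g\sigma\\ \sigma&-a\,\dd f\end{pmatrix}
\]
is integrable, and it is logarithmic away from the origin. By
interpolation we can choose $g$ so that its residues along the $k$ lines
are nilpotent. Its $(m-1)$st symmetric power then satisfies the
hypothesis with $\kappa=0$. On lines through the origin $\sigma$
vanishes. So the exceptional curve $F$ of the blow-up has
$\mu_1(F)=(m-1)(k-2)/2$, while $h_F=k$. Now let $k\to\infty$.
\end{rem}

\section{Truncating the de Rham complex}
\label{sec-truncate}

\subsection{Projective varieties}
Let $X$ now be projective, and put $\E=L|_{X\setminus H}$. For $k\ge0$
consider the complexes
\[
P_k^q=\Omega^q_X\otimes L((k+q)H),\qquad
\tilde P_k^q=\Omega^q_{\tilde X}\otimes\tilde L((k+q)\tilde H).
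\]
The direct limit of the groups $\HH^i(X,P_k^\bullet)$ is
$H^i_{dR}(X\setminus H,\E)$, and likewise on $\tilde X$. The classical
trace map respects these complexes.

\begin{lem}\label{trace}
There are maps
$\pi_*:\HH^i(\tilde X,\tilde P_k^\bullet)\to\HH^i(X,P_k^\bullet)$,
compatible with increasing $k$, such that $\pi_*\pi^*=\deg\pi$.
\end{lem}

\begin{proof}
By GAGA we may work in the analytic topology. Resolve $P_k^q$ by the
Dolbeault complex of $(q,\bullet)$-currents with values in the bundle
$L((k+q)H)$. Locally let $t$ be an equation of $H$, and $A$ the
connection matrix in a frame $b$ of $L$. In the frames $t^{-k-q}b$ the
differential of $P_k^\bullet$ extends to currents as
\[
T\mapsto t\,\del T-(k+q)\,\dd t\wedge T+(tA)\wedge T .
\]
Its coefficients $t$, $\dd t$, $tA$ are holomorphic. Together with
$\bar\del$ it defines a double complex that is independent of the local
choices: the required identities hold for smooth forms outside $H$,
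hence for all smooth forms, hence for currents. The global sections
compute $\HH^i(X,P_k^\bullet)$.

On $\tilde X$ the same formula holds with the pulled back coefficients.
The direct image of currents preserves types. It commutes with $\del$,
with $\bar\del$, and with multiplication by forms from $X$. So it is a
map of double complexes, compatible with increasing $k$. Every class on
$X$ is represented by smooth forms, and for a smooth form $\eta$ one has
$\pi_*\pi^*\eta=(\deg\pi)\eta$.
\end{proof}

\begin{thm}\label{projective}
Let $\kappa$ be as in Theorem \ref{maximum} and
$\lambda=\lceil\kappa+(m-1)/2\rceil$.
\begin{enumerate}
\item The map
$\HH^i(X,P^\bullet_{\lambda+1})\to H^i_{dR}(X\setminus H,\E)$ is
surjective.
\item A class in $\HH^i(X,P^\bullet_k)$ that vanishes in
$H^i_{dR}(X\setminus H,\E)$ vanishes in
$\HH^i(X,P^\bullet_{k+n+2\lambda+1})$.
\end{enumerate}
\end{thm}

\begin{proof}
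Theorem \ref{maximum} and Lemma \ref{restrict} give
$\tilde L(-\lambda\tilde H)\subseteq\LL_0\subseteq
\tilde L(\lambda\tilde H)$. It follows that
$\LL_q\subseteq\tilde L((\lambda+q)\tilde H)$. Put
$G_l^q=\Omega^q(\log E)\otimes\LL_q(l\tilde H)$. Since
$\Omega^q\subseteq\Omega^q(\log E)\subseteq\Omega^q(\tilde H)$, we have
\[
G_0^\bullet\subseteq\tilde P^\bullet_{\lambda+1},\qquad
\tilde P_k^\bullet\subseteq G^\bullet_{k+n+\lambda}
\subseteq\tilde P^\bullet_{k+n+2\lambda+1}.
\]
By Theorem \ref{ES} each $G_l^\bullet$ with $l\ge0$ computes the de Rham
cohomology of $M$. So both assertions hold on $\tilde X$. To deduce them
on $X$, pull the given class back and then apply $\pi_*/\deg\pi$.
\end{proof}

\subsection{Complements of hypersurfaces}
Consider an integrable connection
$\nabla=\dd+f^{-1}\sum A_\mu\dd x_\mu$ on the trivial bundle over
$\C^n\setminus\var(f)$, where $f$ and the $A_\mu$ have degree at most
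$d$. We are in the preceding situation with
\[
X=\PP^n,\qquad L=\OO^m,\qquad H=\operatorname{div}(f)+(d+2)H_\infty .
\]
Here $H_\infty$ is the hyperplane at infinity and
$\operatorname{div}(f)$ is the principal divisor on $\PP^n$. If $F$ is
not exceptional, let $e_F\le h_F$ be its ramification index over
$\pi(F)$.

\begin{lem}\label{lines}
For all lines in a dense open set, the least exponent bound on the line
is the maximum of $|\mu_i(F)|/e_F$ over all $i$ and all non-exceptional
$F$. The set of classes in $\C/\Q$ of the exponents in $\Psi^{-1}$ at
the points of $H$ is also the same for all these lines.
\end{lem}

\begin{proof}
A general line meets $H$ transversally. The preimages of the
intersection points lie in the sets $F^\circ$ with $F$ not exceptional,
and each such $F$ occurs. Near one of them the preimage of the line is a
smooth curve transversal to $F$, with a coordinate $z$ such that
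$t=z^{e_F}$.

On this curve let $G$ be the matrix that expresses the standard frame in
a normal basis. Then $\Psi^{-1}=z^{C_1}\diag(e^{\phi_i})G$. So the least
real part of an exponent of $z$ in a column of $\Psi^{-1}$ is the value
of $\nu$ on the corresponding standard basis vector. The rows of $\Psi$
play the same role for the dual. Now apply Lemmas \ref{restrict} and
\ref{intrinsic}.
\end{proof}

Thus an exponent bound satisfies the hypothesis of Theorem
\ref{maximum}. Give each $x_\mu$ and each $\dd x_\mu$ degree one, and
define the finite dimensional complex
\[
\Gamma_k^q(f,d)=\Big\{\frac{\eta}{f^{k+q}}\ :\
\eta\in\Gamma(\C^n,\Omega^q)^m,\ \deg\eta\le(k+q)(d+2)\Big\}.
\]

\begin{cor}\label{affine}
Let $\kappa$ be an exponent bound, $\lambda=\lceil\kappa+(m-1)/2\rceil$
and $w=n+2\lambda+2$. Let $k\ge0$.
\begin{enumerate}
\item Every class is represented in $\Gamma_{\lambda+1}(f,d)$.
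\item Every exact form in $\Gamma_k(f,d)$ has a primitive in
$\Gamma_{k+w}(f,d)$.
\item If $\nabla y\in\Gamma_k(f,d)$, then
$y\in\Gamma_{k+w}(f,d)+\im\nabla$.
\end{enumerate}
\end{cor}

\begin{proof}
A polynomial form of degree $N$ has a pole of order $N$ or $N+1$ along
$H_\infty$. Hence
\[
\Gamma(\PP^n,P_k^\bullet)\subseteq\Gamma_k^\bullet(f,d)
\subseteq\Gamma(\PP^n,P_{k+1}^\bullet).
\]
By Bott's formula positive twists of $\Omega^q_{\PP^n}$ have no higher
cohomology. So for $k\ge1$ the hypercohomology of $P_k^\bullet$ is the
cohomology of its global sections, and (1) and (2) follow from Theorem
\ref{projective}. For (3), subtract from $y$ the primitive given by (2),
and apply (1) to the difference.
\end{proof}

\section{Bounding the exponents}
\label{sec-exponents}
To run without a supplied $\kappa$ we need an exponent bound of
polynomial bit size. The estimates of Grigoriev and of Bertrand,
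Chirskii and Yebbou for irregular singularities are at least doubly
exponential in the rank (see \cite[\S1]{BRS}), so we prove what we need.

Let $\theta=t\,\dd/\dd t+A$ act on $\C((t))^m$. After extraction of a
root of $t$ it has a normal basis, with matrix $\diag(\q_i)+C$, where
the $\q_i$ involve only negative powers of $t$. We call the $\q_i$ the
\emph{exponential parts}, and write $c_i$ for the diagonal entries of
$C$. We define $\nu$ by (\ref{nu}), with $\ord t=1$. We use the
following known stability theorem.

\begin{thm}[\cite{BV}, \cite{LS}]\label{stability}
If $A$ has size $m$ and a pole of order at most $\rho$, where
$\rho\ge1$, then adding to $A$ a matrix of order at least $m\rho$ does
not change the exponential parts.
\end{thm}

Suppose that a differential module of rank at most $m^2$ has no
exponential part equal to zero, and that $\Lambda$ is a lattice with
$\theta\Lambda\subseteq t^{-\rho}\Lambda$. Then, with respect to
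$\Lambda$,
\begin{equation}\label{inverse}
\ord y\ge\ord\theta y-m^2\rho .
\end{equation}
Otherwise there is a linear map $B$ of order at least $m^2\rho$ with
$By=\theta y$. Then $\theta-B$ kills $y\neq0$ and so has the exponential
part zero, against Theorem \ref{stability}.

\begin{lem}\label{height}
Let the entries of $A$ be quotients of polynomials of degree at most
$d$, with algebraic coefficients of absolute logarithmic height at most
$\tau$. Let $b$ be a standard basis vector. Then $\nu(b)=\re c$ for an
algebraic number $c$ of height at most $(md)^{O(1)}\tau$ that is
congruent modulo $\Q$ to one of the $c_i$.
\end{lem}

\begin{proof}
Call an algebraic number \emph{small} if its height is at most
$(md)^{O(1)}\tau$. Quotients of small numbers, and roots of nonzero
polynomials of degree $(md)^{O(1)}$ with small coefficients, are small.
So is the value at small numbers of an integer polynomial whose degree,
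number of variables and logarithmic length are $(md)^{O(1)}$. This
covers Cramer's rule in size $(md)^{O(1)}$, and the first $(md)^{O(1)}$
coefficients of a quotient of series. We use these rules a bounded
number of times.

Write $b=\sum a_ie_i$, choose $i$ at which the minimum defining $\nu(b)$
is attained, and put $c=\ord a_i+c_i$ and $\q=\q_i$. The conjugates of
$\q$ over $\C((t))$ are exponential parts. So after replacing $t$ by
$t^e$ with $e\le m$ we may assume that $\q\in t^{-1}\C[t^{-1}]$. The
pole order of $A$ is then at most $\rho=md$. We have a decomposition
$\C((t))^m=V_1\oplus V_2$ of differential modules, where $V_1$ has only
the exponential part $\q$ and $V_2$ has the others. Let $P$ be the
projector onto $V_1$, and $j=\dim V_1$.

\smallskip\emph{The pole of $P$.} In a basis of $\C[[t]]^m$ that starts
with a basis of its intersection with $V_1$,
\[
A=\begin{pmatrix}A_1&A_{12}\\0&A_2\end{pmatrix},\qquad
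P=\begin{pmatrix}1&R\\0&0\end{pmatrix}.
\]
The equation $[\theta,P]=0$ says that $\theta R=A_{12}$ in
$\operatorname{Hom}(\C((t))^m/V_1,V_1)$. By (\ref{inverse}) we get
$\ord P\ge-N_0$, where $N_0=(m^2+1)\rho$.

\smallskip\emph{The first coefficients of $P$ are small.} Let $N$ be a
sufficiently large fixed power of $md$. We write $\approx$ for agreement
up to order $N-(md)^{O(1)}$, where the loss does not depend on $N$. Let
$\mathcal T$ be the space of matrices
\[
T=\sum_{k=-N_0}^{N+\rho}T_kt^k\quad\text{with}\quad
\ord\,[\theta,T]\ge N .
\]
It has a basis with small coefficients, and it contains the truncation
of $P$.

For $T\in\mathcal T$ put $T^\flat=PTP+(1-P)T(1-P)$. The difference
$T-T^\flat$ lies in
$\operatorname{Hom}(V_1,V_2)\oplus\operatorname{Hom}(V_2,V_1)$, and
$[\theta,T-T^\flat]\approx0$. Applying (\ref{inverse}) with the induced
lattice gives $T\approx T^\flat$. For $k\le m$,
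\[
t\frac{\dd}{\dd t}\tr(PTP)^k
=k\tr\big((PTP)^{k-1}P[\theta,T]P\big)\approx0,
\]
and similarly with $1-P$. So the characteristic polynomials of $T^\flat$
on $V_1$ and $V_2$ are $\approx$ their constant terms with respect to
$t$. Call these $\chi_1,\chi_2\in\C[y]$.

The resultant of $\chi_1$ and $\chi_2$ is a polynomial function on
$\mathcal T$ of degree at most $m^2$. It is nonzero at the truncation of
$P$, where $\chi_1=(y-1)^j$ and $\chi_2=y^{m-j}$. Hence it is nonzero at
some combination $T$ of our basis with coefficients in
$\{0,\ldots,m^2\}$. Fix this $T$; its coefficients are small.

The product $\chi_1\chi_2$ is the constant term of the characteristic
polynomial of $T$. So its roots are small, and hence so are the
coefficients of $\chi_1$ and $\chi_2$. The same then holds for the
polynomial $g$ of degree less than $m$ with $g\equiv1\pmod{\chi_1}$ and
$g\equiv0\pmod{\chi_2}$. By the Cayley--Hamilton theorem
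$P\approx g(T^\flat)\approx g(T)$. So the coefficients of $P$ up to
order $N-(md)^{O(1)}$ are small.

\smallskip\emph{The coefficients of $\q$ are small.} The principal
$j\times j$ minors of $P$ add up to $1$. So one of them, $\det P_{II}$,
has order at most $0$. The columns of $P$ indexed by $I$ are a basis of
$V_1$, in which $\theta$ has the matrix
$P_{II}^{-1}(t\,\dd P/\dd t+AP)_{II}$. The polar part of its trace is
$j\q$. The first summand contributes $t$ times the logarithmic
derivative of $\det P_{II}$, which has no pole. Hence $j\q$ is the polar
part of $\tr(P_{II}^{-1}(AP)_{II})$. This involves only $(md)^{O(1)}$
coefficients of $P$, a number that does not depend on $N$. So for $N$
large enough the coefficients of $\q$ are small.

\smallskip\emph{The number $c$ is small.} By Cramer's rule there is a
relation
\[
\sum_{k=0}^mu_k(t)(\theta-\q)^kb=0,
\]
where the $u_k$ are polynomials with small coefficients that do not all
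vanish at $0$. Project it to the block of the normal basis that belongs
to $(\q,c_i)$. The projection of $b$ has lowest term $t^{\ord a_i}v$
with $v\ne0$. On terms of that order $\theta-\q$ acts as $c$ plus a
nilpotent matrix. Therefore $\sum u_k(0)c^k=0$, and $c$ is small.
\end{proof}

\begin{prop}\label{apriori}
For integer input as in subsection \ref{notation} there is an exponent
bound of the form $\kappa=2^{(md)^{O(1)}(n+\tau)}$, with an absolute
constant in the exponent.
\end{prop}

\begin{proof}
Fix one of the frames. Points whose coordinates are roots of unity are
Zariski dense. So there is a line $u\mapsto a+ua'$, general in the sense
of Lemma \ref{lines}, such that all coordinates of $a$ and $a'$ are
roots of unity. On this line the coefficients of the system have height
at most $\tau+O(nd)$. Move one of the at most $d+1$ points of $H$ on the
line to the origin, and apply Lemma \ref{height} to the system and to
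its dual. It follows that the least exponent bound is $|\re c|$ for an
algebraic number $c$ of height at most $(md)^{O(1)}(n+\tau)$.

It remains to bound the degree of $c$. Up to sign, its class lies in the
subset of $\C/\Q$ described in Lemma \ref{lines}. That set has at most
$m(d+1)$ elements. It is stable under $\operatorname{Aut}(\C)$, because
it does not depend on the general line and $\nabla$ is defined over
$\Q$. Two conjugates of $c$ that differ by a rational number are equal,
since they have the same trace. So $c$ has degree at most $m(d+1)$.
Finally, $\log|c|$ is at most the product of the degree and the height.
\end{proof}

\section{Computing de Rham cohomology with support}
\label{sec-algorithm}
We return to the complex (\ref{MV}). Let $\kappa$ be an exponent bound
and let $w$ be as in Corollary \ref{affine}. On $U_{I,J}$ we use the
frame of $U_{\min I}$. If $(I,J)$ has \v Cech degree $\ell$, the
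connection matrix can be written with denominator $f_{I,J}$ and degrees
at most $(\ell+1)d$. The number $\kappa$ is still an exponent bound for
it. Put
\[
MV_k^\bullet=\bigoplus_{\ell}\ \bigoplus_{|I|+|J|-1=\ell}
\Gamma_{k+\ell}^{\bullet-\ell}\big(f_{I,J},(\ell+1)d\big)
\subseteq MV^\bullet .
\]
This is a subcomplex. Indeed, adjoining an index multiplies $f_{I,J}$ by
a polynomial $g$ of degree at most $d$. The identity
$\eta/f^j=\eta g^j/(fg)^j$ shows that restriction preserves the lower
index of $\Gamma$. A change of frame multiplies by a matrix that can be
written with denominator $gf_{I,J}$ and numerator of degree at most
$(\ell+2)d$. This raises the lower index by at most one.

\begin{prop}\label{image}
Let $N=(2n+1)w$. For $0\le i\le2n$,
\[
H^i_{dR,Z}(U,\E)\cong
\im\big(H^i(MV_N^\bullet)\to H^i(MV_{2N}^\bullet)\big).
\]
\end{prop}

\begin{proof}
Let $D$ be the total differential. We claim that if $y\in MV^i$ and
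$Dy\in MV_k$, then $y\in MV_{k+(i+1)w}+\im D$.

Write $y=y_0+\cdots+y_i$ by \v Cech degree. Then $\nabla y_0\in MV_k$.
By Corollary \ref{affine}(3) we can subtract the coboundary of an
element of \v Cech degree $0$ so that $y_0\in MV_{k+w}$. This does not
change $Dy$, and it follows that $\nabla y_1\in MV_{k+w}$. In the same
way we arrange that $y_1\in MV_{k+2w}$, without changing $y_0$. After
$i+1$ steps the claim is proved.

Applied to a cocycle with $k=0$, the claim shows that every class is
represented in $MV_N$. Applied to a primitive with $k=N$, it shows that
a cocycle of $MV_N$ that is exact in $MV$ is exact in $MV_{2N}$.
\end{proof}

\begin{alg}\label{algorithm}
Input: the polynomials $f_i,g_j$ and the matrices $A_{i,\mu},T_{ij}$ of
subsection \ref{notation}; an integer $0\le i\le2n$; optionally an
integral exponent bound $\kappa\ge1$.

Output: a basis of $H^i_{dR,Z}(U,\E)$.

Begin
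\begin{enumerate}
\item If no $\kappa$ is supplied, take that of Proposition
\ref{apriori}.
\item Set $N=(2n+1)\big(n+2\lceil\kappa+(m-1)/2\rceil+2\big)$.
\item In the monomial bases, write down the differentials
$MV_N^i\to MV_N^{i+1}$ and $MV_{2N}^{i-1}\to MV_{2N}^i$, and the
inclusion $MV_N^i\to MV_{2N}^i$.
\item Return a maximal family of cocycles of $MV_N^i$ that is linearly
independent modulo the coboundaries of $MV_{2N}^\bullet$.
\end{enumerate}

End.
\end{alg}

\begin{thm}\label{main}
Let $\E$, $U$ and $Z$ be given as in subsection \ref{notation}, by
polynomials of degree at most $d$ with integer coefficients of at most
$\tau$ bits.
\begin{enumerate}
\item The dimensions of all $H^i_{dR}(U,\E)$ and $H^i_{dR,Z}(U,\E)$ can
be computed in space polynomial in $n,m,d,\tau,\log(r+s)$. Bases can be
computed in time exponential in such a polynomial.
\item If an exponent bound $\kappa\ge1$ is supplied, bases can be
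computed with $(nmd\kappa(r+s))^{O(n)}\tau^{O(1)}$ bit operations.
\end{enumerate}
\end{thm}

\begin{proof}
Algorithm \ref{algorithm} is correct by Proposition \ref{image}. Put
$B=nmd\kappa(r+s)$. Only \v Cech degrees up to $2n+1$ occur, so there
are at most $(r+s+1)^{2n+2}$ pairs $(I,J)$. All numerators have degree
$B^{O(1)}$. The matrices in step (3) therefore have size $B^{O(n)}$.
Their entries are integers of $B^{O(1)}\tau$ bits, obtained from
products of $B^{O(1)}$ input polynomials and their derivatives. Linear
algebra over $\Q$ takes polynomial time, which proves (2).

The dimension of the image in Proposition \ref{image} is a sum of signed
ranks of block matrices built from these three matrices. Iterated
products \cite{BCP} and ranks \cite{Mu} are computed by uniform circuits
of depth polylogarithmic in the size of the dense data. By \cite{Bo} the
dimension is thus computable in space $(n\log B+\log\tau)^{O(1)}$. For
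the $\kappa$ of Proposition \ref{apriori}, $\log B$ is bounded by a
polynomial in $n,m,d,\tau,\log(r+s)$. This proves (1).
\end{proof}

\begin{rem}\label{optimal}
\hfill
\par{\ref{optimal}.1.} The problem is PSPACE-hard for the trivial
connection. If $U$ is the complement of the cone over a nonempty
projective variety $Y\subsetneq\PP^{n-1}$, then by Alexander duality $Y$
has $1+\dim H^{2n-2}(U,\C)$ connected components. Deciding connectedness
of $Y$ is PSPACE-hard \cite{S1}.
\par{\ref{optimal}.2.} The exponent $O(n)$ in (2) has the right order.
For $\nabla=\dd+\dd(x_1^d+\cdots+x_n^d)$ on $\C^n$, the group $H^n_{dR}$
has dimension $(d-1)^n$.
\par{\ref{optimal}.3.} The pole orders must grow linearly in $\kappa$,
because the kernel of $\dd+\kappa\,\dd x/x$ is spanned by $x^{-\kappa}$
for integral $\kappa$. We do not know whether, for fixed $n$, the
dimensions alone can be found in time polynomial in $\log\kappa$.
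\end{rem}

\section{Arbitrary holonomic coefficients}
\label{sec-hard}
Let $D_n$ be the Weyl algebra. A finite presentation of a $D_n$-module
is a system of linear differential equations. The homomorphisms from the
module to a module $\mathcal F$ are the solutions of the system in
$\mathcal F$. We write operators as lists of monomials with exponents in
unary.

As in the construction of E.~Mayr and A.~Meyer \cite{MM}, we shall
square an exponent repeatedly. Auxiliary variables allow us to do so
with a single recursive call at each stage.

\begin{lem}\label{power}
Let $P$ be one of the derivations of $D_n$, and $k\ge0$. In time
polynomial in $n$ and $k$ one can write down a system over $D_{n+2k}$
with two distinguished unknowns $u,u'$ and the following property. In
every module, its solutions correspond bijectively to the pairs $(u,u')$
such that $u$ is killed by the $2k$ new derivations and
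$u'=P^{2^{2^k}}u$.
\end{lem}

\begin{proof}
We describe one stage, for an arbitrary operator $P$ and an integer
$K\ge1$. Let $y,z$ be new variables. Let
$\epsilon_0,\epsilon_1,\epsilon_2$ be the Lagrange polynomials for the
nodes $0,1,2$, evaluated at $y\del_y$. Put
\[
Q=\epsilon_0P+\epsilon_1z+\epsilon_2\del_z .
\]
Take unknowns $u,u',h,a,b,v,v'$. Require that $\del_y$ kill the first
five, that $\del_z$ kill $u$ and $u'$, and that
\[
v=h+yu'+y^2h,\quad v'=a+yb,\quad h-za=u-b,\quad v'=Q^Kv .
\]
In any module the sum of the spaces $y^j\ker\del_y$ is direct, and
likewise for $z$. So the last equation says that
\[
a=P^Kh,\qquad b=z^Ku',\qquad \del_z^Kh=0 .
\]
Hence $h=\sum_{j<K}z^ju_j$ with unique $u_j\in\ker\del_z$. The equation
$h-zP^Kh=u-z^Ku'$ now means that $u_0=u$, $u_j=P^Ku_{j-1}$ and
$u'=P^Ku_{K-1}$. So the solutions correspond bijectively to the elements
$u$ killed by $\del_y$ and $\del_z$, and they satisfy $u'=P^{K^2}u$.

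Start with $K^2=2^{2^k}$, and replace the equation $v'=Q^Kv$ by the same
construction, again and again. The map $u\mapsto v$ is injective and
commutes with the derivations introduced later. So these kill $v$
exactly when they kill $u$.

After $k$ stages there remains an equation $v'=Q_k^2v$. Here $Q_0=P$,
and $Q_i$ arises from $Q_{i-1}$ as $Q$ arises from $P$. Introduce
unknowns for $Q_iv$ and $Q_iQ_kv$, $0\le i\le k$. The recursion for the
$Q_i$ determines them by equations of bounded size. The whole system has
$O(k+1)$ equations, each of bounded size.
\end{proof}

\begin{thm}\label{hard}
Given presentations over $\Q$ of two holonomic modules over a Weyl
algebra, it is EXPSPACE-hard to decide whether their zeroth de Rham
cohomology groups have the same dimension. In particular, no algorithm
computes the dimensions of the de Rham cohomology groups of holonomic
modules in polynomial space.
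\end{thm}

\begin{proof}
We use two facts from \cite{MM}. First, deciding whether
$g\in(g_1,\ldots,g_l)$ in $\Q[\xi_1,\ldots,\xi_n]$ is EXPSPACE-hard.
Second (Hermann's bound), there is a $k$, polynomial in the input size,
such that membership implies a representation $g=\sum a_ig_i$ in which
all terms have degree at most $K=2^{2^k}$. We may assume
$K^2>K+\deg g$.

Denote homogenization with a variable $\xi_0$ by a superscript $h$, and
put
\[
J=(g_1^h,\ldots,g_l^h,\xi_0^{K^2},\ldots,\xi_n^{K^2}),\qquad
J'=J+(\xi_0^Kg^h).
\]
The powers $\xi_i^{K^2}$ do not contribute in degree $K+\deg g$. So
$g\in(g_1,\ldots,g_l)$ if and only if $J=J'$.

Apply Lemma \ref{power} at most $n+2$ times, with the same unknown $u$
and with disjoint sets of auxiliary variables. This gives, in polynomial
time, a system whose solutions are the elements $u$ killed by $J(\del)$
and by all auxiliary derivations, and a second such system for $J'$. By
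Yoneda's lemma the first system presents the module
$D\otimes_{\C[\del]}\C[\xi]/J$. Here $D$ is the Weyl algebra in all the
variables, $\del_i$ acts as $\xi_i$, and the auxiliary derivations act
as zero.

Since $D$ is free over $\C[\del]$, this module is an iterated extension
of $\dim\C[\xi]/J$ copies of the polynomial ring. So it is holonomic,
and by the Poincar\'e lemma its $H^0_{dR}$ has dimension
$\dim\C[\xi]/J$. The same holds for $J'$. The two dimensions agree
exactly when $J=J'$. The last assertion follows from the space hierarchy
theorem.
\end{proof}

The modules in this proof are connections on affine space whose rank is
not polynomially bounded in the size of the presentation. So the theorem
is consistent with Theorem \ref{main}, and it shows that connection
matrices cannot be replaced there by generators and relations.

\begin{thebibliography}{BCP}

\bibitem[BV]{BV} D.~G. Babbitt and V.~S. Varadarajan, Formal reduction
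theory of meromorphic differential equations: a group theoretic view,
\emph{Pacific J. Math.} 109 (1983), 1--80.

\bibitem[Ba1]{Ba1} S.~Basu, Computing the first few Betti numbers of
semi-algebraic sets in single exponential time, \emph{J. Symbolic
Comput.} 41 (2006).

\bibitem[Ba2]{Ba2} S.~Basu, Algorithmic semi-algebraic geometry and
topology -- recent progress and open problems, arXiv:0708.2854.

\bibitem[BK]{BK} S.~Basu and N.~Karisani, Efficient simplicial
replacement of semi-algebraic sets, arXiv:2009.13365.

\bibitem[Bo]{Bo} A.~Borodin, On relating time and space to size and
depth, \emph{SIAM J. Comput.} 6 (1977).

\bibitem[BCP]{BCP} A.~Borodin, S.~Cook and N.~Pippenger, Parallel
computation for well-endowed rings and space-bounded probabilistic
machines, \emph{Inform. and Control} 58 (1983).

\bibitem[BRS]{BRS} A.~Bostan, T.~Rivoal and B.~Salvy, Explicit degree
bounds for right factors of linear differential operators,
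arXiv:1906.05529.

\bibitem[De]{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a
points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer,
1970.

\bibitem[DD]{DD} P.~Deligne and A.~Dimca, Filtrations de Hodge et par
l'ordre du p\^ole pour les hypersurfaces singuli\`eres, \emph{Ann. Sci.
\'Ecole Norm. Sup.} 23 (1990).

\bibitem[ES]{ES} H.~Esnault and C.~Sabbah, Good lattices of algebraic
connections, \emph{Doc. Math.} 24 (2019); arXiv:1812.06278.

\bibitem[HT]{HT} H.~Hu and J.-B. Teyssier, Cohomological boundedness for
flat bundles on surfaces and applications, arXiv:2204.14230.

\bibitem[Ka]{Ka} Y.~Kawamata, Characterization of abelian varieties,
\emph{Compositio Math.} 43 (1981).

\bibitem[Ke]{Ke} K.~S. Kedlaya, Good formal structures for flat
meromorphic connections, II: excellent schemes, \emph{J. Amer. Math.
Soc.} 24 (2011); arXiv:1001.0544.

\bibitem[LS]{LS} D.~A. Lutz and R.~Sch\"afke, On the identification and
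stability of formal invariants for singular differential equations,
\emph{Linear Algebra Appl.} 72 (1985), 1--46.

\bibitem[MM]{MM} E.~W. Mayr and A.~R. Meyer, The complexity of the word
problems for commutative semigroups and polynomial ideals, \emph{Adv.
Math.} 46 (1982).

\bibitem[Mo1]{Mo1} T.~Mochizuki, \emph{Wild harmonic bundles and wild
pure twistor $D$-modules}, Ast\'erisque 340 (2011).

\bibitem[Mo2]{Mo2} T.~Mochizuki, Algebraic integrable connections with
bounded irregularity, arXiv:2603.02750.

\bibitem[Mu]{Mu} K.~Mulmuley, A fast parallel algorithm to compute the
rank of a matrix over an arbitrary field, \emph{Combinatorica} 7 (1987).

\bibitem[OT]{OT} T.~Oaku and N.~Takayama, An algorithm for de Rham
cohomology groups of the complement of an affine variety via $D$-module
computation, \emph{J. Pure Appl. Algebra} 139 (1999).

\bibitem[Pa]{Pa} A.~N. Parshin, On the arithmetic of two-dimensional
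schemes. I. Distributions and residues, \emph{Izv. Akad. Nauk SSSR Ser.
Mat.} 40 (1976).

\bibitem[S1]{S1} P.~Scheiblechner, On the complexity of deciding
connectedness and computing Betti numbers of a complex algebraic
variety, \emph{J. Complexity} 23 (2007).

\bibitem[S2]{S2} P.~Scheiblechner, Castelnuovo--Mumford regularity and
computing the de Rham cohomology of smooth projective varieties,
arXiv:0905.2212.

\bibitem[S3]{S3} P.~Scheiblechner, Effective de Rham cohomology -- the
general case, arXiv:1203.5706.

\bibitem[W]{W} U.~Walther, Algorithmic computation of de Rham cohomology
of complements of complex affine varieties, \emph{J. Symbolic Comput.}
29 (2000).

\end{thebibliography}

\end{document}
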